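\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{facts}[equation]{Facts}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\shr}{shr}
\DeclareMathOperator{\otp}{otp}
\newcommand{\Null}{\mathcal N}
\newcommand{\Meag}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
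\newcommand{\cont}{2^{\aleph_0}}
\newcommand{\res}{\mathord{\upharpoonright}}

\title[Real-valued measurable cardinals and Cicho\'n's diagram]{Real-Valued Measurable Cardinals, Sierpi\'nski Sets and Cicho\'n's Diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $\kappa\le\cont$ is real-valued measurable, then
\[
\mathfrak d<\kappa\quad\text{and}\quad\shr(\Null)<\kappa .
\]
Moreover, there is a Sierpi\'nski set of size $\kappa$, and $\{0,1\}^\kappa$ has a non-null subset of size $\aleph_1$. This answers four questions of Fremlin. If in addition $\cont<\kappa^{+\omega}$, then
\[
\aleph_1=\non(\Null)\le\mathfrak b\le\mathfrak d<\kappa\le\cov(\Null)=\cont .
\]
\end{abstract}

\maketitle

\section*{Introduction}

We take for granted the cardinal characteristics of Cicho\'n's diagram and the inequalities between them, drawn here as arrows (see~\cite{BJ}):
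\[
\xymatrix@=1.6ex{
 & \cov(\Null)\ar[r] & \non(\Meag)\ar[r] & \cof(\Meag)\ar[r] & \cof(\Null)\ar[r] & \cont\\
 & & \mathfrak b\ar[r]\ar[u] & \mathfrak d\ar[u] & & \\
\aleph_1\ar[r] & \add(\Null)\ar[r]\ar[uu] & \add(\Meag)\ar[r]\ar[u] & \cov(\Meag)\ar[r]\ar[u] & \non(\Null)\ar[uu] &
}
\]
We also use the shrinking number $\shr(\Null)$, the least $\theta$ such that every non-null set of reals has a non-null subset of size at most $\theta$. A Sierpi\'nski set is an uncountable set of reals whose intersection with each null set is countable.

A real-valued measurable cardinal $\kappa\le\cont$ is called \emph{atomlessly measurable}. There is one if and only if Lebesgue measure extends to a countably additive measure on all sets of reals. Such a cardinal decides a good part of the diagram: $\non(\Null)=\aleph_1$ and $\mathfrak b<\kappa\le\cov(\Null)$. In the special case $\kappa=\cont$, an argument going back to~\cite{BK} gives $\mathfrak d<\kappa$. It is also known that for every uncountable $\lambda<\kappa$ there are a Sierpi\'nski set of size $\lambda$ and a non-null subset of $\{0,1\}^\lambda$ of size $\aleph_1$. For these results and their history see~\cite{Fr93} and~\cite[\S544]{Fr5}. Fremlin~\cite[544Z]{Fr5} asks, for $\kappa$ atomlessly measurable:
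\begin{enumerate}
\item Can $\kappa$ be less than $\mathfrak d$?
\item Can $\kappa$ be less than or equal to $\shr(\Null)$?
\item Must there be a Sierpi\'nski set of size $\kappa$?
\item Can all subsets of $\{0,1\}^\kappa$ of size $\aleph_1$ be null?
\end{enumerate}
We prove in ZFC that the answer to (3) is yes and that the other answers are no (Theorem~\ref{thm:main}). This is what happens in Solovay's model~\cite{Sol}, obtained by adding random reals to a model with a measurable cardinal. But not every atomlessly measurable cardinal arises in this way~\cite{GS}, and the category analogue of~(3) can fail~\cite{KS}.

The first part of the paper is measure theory and involves no forcing. Its main point is that a set of fewer than $\kappa$ reals has full outer measure for fewer than $\kappa$ pairwise singular measures (Lemma~\ref{lem:few}).

In the second part we carry out recursive constructions of length $\kappa$, and study their images in the Boolean-valued ultrapower given by the measure. Besides the four answers, this yields $\cov(\Null)\ge\min(\cont,\kappa^{+\omega})$. So if $\cont<\kappa^{+\omega}$, the diagram has at most four values:
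\[
\xymatrix@=2.5ex{
 & \cont\ar[r] & \cont\ar[r] & \cont\ar[r] & \cont\ar[r] & \cont\\
 & & \mathfrak b\ar[r]\ar[u] & \mathfrak d\ar[u] & & \\
\aleph_1\ar[r] & \aleph_1\ar[r]\ar[uu] & \aleph_1\ar[r]\ar[u] & \aleph_1\ar[r]\ar[u] & \aleph_1\ar[uu] &
}
\]
Here $\kappa$ lies strictly above the two lower rows. We do not know whether the bound on the continuum can be dropped from this last result.

The plan of the proof resembles that of Kellner, T\u{a}nasie and Tonti~\cite{KTT}, who apply a method of Shelah. They build a forcing iteration with suitable witnesses, and stretch it by a Boolean ultrapower embedding $j\colon V\to M$. To analyse the image from outside $M$, they use the closure of $M$ and the fact that each element of $j(Y)$ is a mixture of $\kappa$ many elements of $Y$. We treat sequences of reals in a similar way, with a measure in place of their ultrafilter; the resulting embedding is the generic one of~\cite{Sol}. A mixture of reals then has a probability distribution. The new ingredient is that we can guess this distribution, up to absolute continuity, before the construction is finished.

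Two other papers are close to ours. Gitik and Shelah~\cite[Thm.~1.1]{GS} also need to find enough countable ground model sets in a small part of a generic ultrapower, and use Shelah's strong covering theorem for this; Lemma~\ref{lem:ground} is an elementary substitute that suffices here. Larson, Neeman and Shelah~\cite{LNS} use that each real in a random extension is random over an intermediate model for some measure of that model. Lemmas~\ref{lem:guess} and~\ref{lem:overW} are versions of this fact for which no such model has to be given.

\section{The measure}\label{sec:measure}

\subsection{Basic facts}

\begin{assumption}
$\kappa\le\cont$ is uncountable, and $\nu$ is a $\kappa$-additive probability measure that is defined on all subsets of $\kappa$ and vanishes on singletons.
\end{assumption}

A set is \textbf{small} if it has size less than $\kappa$. The union of a small family of $\nu$-null sets is $\nu$-null. ``Almost all $i$'' refers to $\nu$.

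The letters $P,Q$ denote Polish spaces, and a \textbf{measure on} $P$ is a Borel probability measure. Every function $f\colon\kappa\to P$ is a random variable; its \textbf{law} is the measure $B\mapsto\nu(f^{-1}(B))$. We write $\mu_I$ for the coin tossing measure on $\{0,1\}^I$. Each $\mu_I$-null set is contained in a null set of the product $\sigma$-algebra, and each set of this $\sigma$-algebra depends on countably many coordinates.

We quote the following results.

\begin{facts}\label{facts:quoted}
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $\kappa$ is weakly inaccessible, and $\nu$ can be chosen to be normal (Ulam, Solovay; see~\cite{Sol}).
\item For $\lambda<\kappa$, the order $([\lambda]^{\le\aleph_0},\subseteq)$ has a small cofinal subset (Shelah~\cite{Sh}; see~\cite[542I]{Fr5}).
\item No small family of $\mu_{\omega_1}$-null sets covers $\{0,1\}^{\omega_1}$. In particular $\cov(\Null)\ge\kappa$ (see~\cite[544B]{Fr5}).
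\item $\kappa$ remains atomlessly measurable after forcing with a measure algebra (\cite{Sol}; see~\cite[\S555]{Fr5}).
\end{enumerate}
\end{facts}

The next lemma is also known. Part (b) is a special case of Kunen's Fubini inequality~\cite[543C]{Fr5}.

\begin{lemma}\label{lem:fubini}
Let $m$ be a measure on $P$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item There are a Polish space $C$ and a Borel set $N\subseteq C\times P$ such that all sections $N_u$ $(u\in C)$ are $m$-null, and every $m$-null set is contained in one of them.
\item Given $m$-null sets $H_i$ $(i<\kappa)$, there is an $m$-null Borel set $H$ such that $\nu\{i: z\in H_i\}=0$ for all $z\notin H$.
\item The union of an increasing $\kappa$-sequence of $m$-null sets is $m$-null.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(U_n)_{n\in\omega}$ be a base of $P$. For $u\in\{0,1\}^{\omega\times\omega}$ put $O_{u,k}=\bigcup\{U_n: u(k,n)=1\}$. Let $C$ be the closed set of all $u$ with $m(O_{u,k})\le2^{-k}$ for all $k$, and let $N_u=\bigcap_kO_{u,k}$. This works by outer regularity.

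(b) Choose $u_i\in C$ with $H_i\subseteq N_{u_i}$. The set $\{(i,z):z\in N_{u_i}\}$ is measurable for $\nu\times m$. By Fubini's theorem, $H=\{z:\nu\{i:z\in N_{u_i}\}>0\}$ is an $m$-null Borel set.

(c) A point of the union lies in almost all terms of the sequence, so (b) applies.
\end{proof}

\subsection{Measures on small sets}

A set $Z\subseteq P$ is \textbf{$m$-full} if every Borel superset of $Z$ has $m$-measure one.

\begin{lemma}\label{lem:few}
Let $Z\subseteq P$ be small. Then every family of pairwise singular measures for which $Z$ is full is small.
\end{lemma}

\begin{proof}
Suppose that $(m_i)_{i<\kappa}$ is such a family. Define a measure $\bar m$ on $P$ by
\[
\bar m(B)=\int m_i(B)\,d\nu(i).
\]
Let $h_i$ be the density of the part of $m_i$ that is absolutely continuous with respect to $\bar m$. As the $m_i$ are pairwise singular, the sets $\{h_i>0\}$ are pairwise disjoint modulo $\bar m$. So only countably many of them have positive measure. For all other $i$, choose an $\bar m$-null Borel set $H_i$ with $m_i(H_i)=1$; for the exceptional $i$, let $H_i=\emptyset$.

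Let $H$ be given by Lemma~\ref{lem:fubini}(b) for $\bar m$. Almost all $i$ have the following three properties:
\begin{itemize}
\item $m_i(H_i)=1$.
\item $m_i(H)=0$, because $\bar m(H)=0$.
\item $H_i\cap(Z\setminus H)=\emptyset$, because each point of $Z\setminus H$ rules out only a $\nu$-null set of indices, and $Z$ is small.
\end{itemize}
For such an $i$, the Borel set $H_i\setminus H$ has $m_i$-measure one and is disjoint from $Z$. So $Z$ is not $m_i$-full, a contradiction.
\end{proof}

\begin{definition}\label{def:F}
For every small $Z\subseteq P$, fix a maximal family $F(Z)$ of pairwise singular measures on $P$ for which $Z$ is full.
\end{definition}

Thus $F(Z)$ is small.

\begin{lemma}\label{lem:catch}
Let $m$ be a measure on $P$, and let $Z\subseteq P$ be small and not $m$-null. Then there are $m'\in F(Z)$ and a Borel set $H$ such that $m(H)>0$ and the restriction of $m$ to $H$ is absolutely continuous with respect to $m'$.
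\end{lemma}

\begin{proof}
Let $B$ be a Borel superset of $Z$ of least possible $m$-measure. Then $Z$ is full for the measure $m_0=m(\,\cdot\cap B)/m(B)$. By maximality, some $m'\in F(Z)$ is not singular to $m_0$, and therefore not singular to $m$. The Lebesgue decomposition of $m$ with respect to $m'$ gives $H$.
\end{proof}

\subsection{Countable sets of ordinals}

For each $\alpha<\kappa$, fix a small cofinal family $\cC_\alpha\subseteq[\alpha]^{\le\aleph_0}$. Let $\cC_\alpha^+$ consist of all unions of weakly increasing $\omega_1$-sequences of members of $\cC_\alpha$. The following proof adapts the usual argument that a measure algebra adds no new set of ordinals all of whose countable pieces are old.

\begin{lemma}\label{lem:chains}
$\cC^+_\alpha$ is small.
\end{lemma}

\begin{proof}
Suppose that $b_i$ $(i<\kappa)$ are distinct members of $\cC_\alpha^+$. Let $\Sigma$ be the $\sigma$-algebra on $\kappa$ generated by the sets $E_\xi=\{i:\xi\in b_i\}$ for $\xi<\alpha$.

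If $\nu\res\Sigma$ has an atom $E$, then $E$ is almost contained in or almost disjoint from each $E_\xi$. By $\kappa$-additivity, $b_i$ is the same for almost all $i\in E$, which is impossible.

So $\nu\res\Sigma$ is atomless. For each $n$, choose a finite partition of $\kappa$ into sets from $\Sigma$ of measure at most $2^{-n}$. There is a countable $c\subseteq\alpha$ such that all pieces of these partitions lie in the $\sigma$-algebra generated by $\{E_\xi:\xi\in c\}$. As $c$ is countable, each $b_i\cap c$ equals $c'\cap c$ for some $c'\in\cC_\alpha$. So the function $i\mapsto b_i\cap c$ has small range, and is constant on some set $E$ of positive measure. But then $E$ is contained in one piece of each partition, a contradiction.
\end{proof}

\begin{definition}\label{def:star}
Fix a cofinal family $\cD\subseteq[\omega_2]^{\le\aleph_0}$ of size $\aleph_2$. For a set $b$ of ordinals, let $e_b\colon\otp(b)\to b$ be its increasing enumeration. Put
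\[
\cC^*_\alpha=\{\,e_b[d\cap\otp(b)] : b\in\cC^+_\alpha,\ d\in\cD\,\}.
\]
\end{definition}

This is again a small family of countable subsets of $\alpha$. Its advantage over $\cC_\alpha$ will appear in Lemma~\ref{lem:ground}.

\subsection{Random matrices}

\begin{definition}
Let $m$ be a measure on $P$, and let $X\colon\kappa\to P$ and $Y\colon\kappa\to Q$. A Borel set $T\subseteq Q\times P$ is \textbf{thin} if all its sections $T_y$ $(y\in Q)$ are $m$-null. We call $X$ \textbf{$m$-random over $Y$} if for each thin $T$ we have $(Y(i),X(i))\notin T$ for almost all $i$.
\end{definition}

By Fubini's theorem, this holds if and only if the law of $(Y,X)$ is absolutely continuous with respect to the product of the law of $Y$ and $m$. It then also holds with any Borel function of $Y$ in place of $Y$.

The next lemma is a version of the fact that a measure algebra adds a Sierpi\'nski set. It does not require independence.

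\begin{lemma}\label{lem:sierp}
Let $J$ be a set of ordinals, and let $m,C,N$ be as in Lemma~\ref{lem:fubini}(a). Suppose that $X_t\colon\kappa\to P$ $(t\in J)$ are such that $X_t$ is $m$-random over $(X_s)_{s\in a}$ for every countable $a\subseteq J\cap t$. Then for every $g\colon\kappa\to C$, all but countably many $t\in J$ satisfy
\[
\nu\{i: X_t(i)\in N_{g(i)}\}=0 .
\]
\end{lemma}

\begin{proof}
Otherwise let $(t_\xi)_{\xi<\omega_1}$ be an increasing sequence of exceptions. Let $\Sigma_\xi$ be the $\sigma$-algebra generated by the $X_{t_\eta}$ for $\eta<\xi$. Then $\Sigma=\bigcup_{\xi<\omega_1}\Sigma_\xi$ is a $\sigma$-algebra. Let $i\mapsto p_i$ be a regular conditional distribution of $g$ given $\Sigma$. This is a $\Sigma$-measurable map into the standard Borel space of measures on $C$, so it is $\Sigma_\xi$-measurable for some $\xi<\omega_1$. Hence $p_i=p(Y(i))$, where $Y=(X_{t_\eta})_{\eta<\xi}$ and $p$ is a Borel function on $P^\xi$.

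Consider the Borel set
\[
T=\bigl\{(y,x)\in P^\xi\times P:\ p(y)(\{u: x\in N_u\})>0\bigr\}.
\]
It is thin, by Fubini's theorem for the measures $p(y)\times m$. The variable $X=X_{t_\xi}$ is $\Sigma$-measurable, and therefore
\[
\nu\{i:X(i)\in N_{g(i)}\}=\int p(Y(i))\bigl(\{u:X(i)\in N_u\}\bigr)\,d\nu(i).
\]
As $X$ is $m$-random over $Y$, the integrand vanishes almost everywhere. So $t_\xi$ is not an exception after all.
\end{proof}

\begin{definition}
Let $I$ be a set of ordinals. A family of functions $X_{\alpha,\xi}\colon\kappa\to\{0,1\}$, for $\alpha\in I$ and $\xi<\omega_1$, is a \textbf{random matrix} if
\[
(X_{\alpha,\xi})_{\xi<\delta}\text{ is $\mu_\delta$-random over }(X_{\beta,\xi})_{\beta\in a,\,\xi<\delta}
\]
whenever $\alpha\in I$, $a\subseteq I\cap\alpha$ is countable, and $\omega\le\delta<\omega_1$.
\end{definition}

\begin{lemma}\label{lem:indep}
Given a random matrix and a countable $a\subseteq I$, there is a $\delta<\omega_1$ such that the $X_{\alpha,\xi}$ with $\alpha\in a$ and $\delta\le\xi<\omega_1$ are independent fair bits.
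\end{lemma}

\begin{proof}
Fix $\alpha\in a$, and put $X=(X_{\alpha,\xi})_{\xi<\omega_1}$ and $Y=(X_{\beta,\xi})_{\beta\in a\cap\alpha,\,\xi<\omega_1}$. We consider their laws on the product $\sigma$-algebras. Each measurable set depends only on the coordinates with $\xi$ below some countable ordinal. So the law of $(Y,X)$ is absolutely continuous with respect to the product of the law of $Y$ and $\mu_{\omega_1}$. Its density likewise depends only on the coordinates with $\xi<\delta_\alpha$, for some $\delta_\alpha<\omega_1$. It follows that $(X_{\alpha,\xi})_{\xi\ge\delta_\alpha}$ consists of independent fair bits, and is independent of $Y$.

Let $\delta=\sup_{\alpha\in a}\delta_\alpha$. For each $\alpha\in a$, the block $(X_{\alpha,\xi})_{\xi\ge\delta}$ is independent of all earlier blocks together. By induction, any finitely many blocks are independent.
\end{proof}

\section{The Boolean ultrapower of the measure}\label{sec:ultra}

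\subsection{The embedding}

We assign to a formula $\varphi$ and functions $f_1,\dots,f_n\colon\kappa\to V$ the truth value $\{i:\varphi(f_1(i),\dots,f_n(i))\}$, modulo $\nu$-null sets. This gives a Boolean-valued ultrapower of $V$ over the measure algebra $\mathbb B$ of $\nu$. We study it by forcing with $\mathbb B$, and regard sets of positive measure as conditions. Let $G$ be the generic ultrafilter on $\mathcal P(\kappa)^V$.

We take $\nu$ to be normal. The following is standard, see~\cite{Sol} or~\cite{For}.

\begin{facts}\label{facts:ultra}
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item The ultrapower of $V$ by $G$ is well-founded. Let $M$ be its transitive collapse, and let $[f]\in M$ be the element given by $f\in V$. Then $M\models\varphi([f])$ if and only if $\{i:\varphi(f(i))\}\in G$.
\item The canonical map $j\colon V\to M$ is elementary, with critical point $\kappa$. If $Y$ is small, then $j(Y)=j''Y$.
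\item In $V[G]$, the model $M$ is closed under $\kappa$-sequences. In particular, $M$ and $V[G]$ have the same reals and the same countable sets of ordinals.
\item $\mathbb B$ is ccc. So it preserves cardinals, and for every name of a countable set of ordinals there is a countable set in $V$ that is forced to contain it.
\end{enumerate}
\end{facts}

The elements of $j(Y)$ are the $[f]$ with $f\colon\kappa\to Y$. As in~\cite{KTT}, we think of $[f]$ as a mixture of the values of $f$. Polish spaces and Borel sets are coded by reals, and $j$ fixes the codes. So for a Borel set $B\subseteq P$, the set $j(B)$ is the reinterpretation of $B$ in $V[G]$, and $[f]\in j(B)$ if and only if $f^{-1}(B)\in G$.

After restricting $\nu$ to a suitable condition and normalizing, we may add:

\begin{assumption}
There is an ordinal $\kappa^*$ such that $j(\kappa)=\kappa^*$ is forced.
\end{assumption}

\subsection{The ultrapower of a set of reals}

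Let $m\in V$ be a measure on $P$. A point $x\in j(P)$ is \textbf{$m$-random over $V$} if $x\notin j(B)$ for all $m$-null Borel sets $B\in V$.

Every $[f]$ is random over $V$ for the law of $f$. However, that law is known only when all of $f$ is known. The next lemma replaces it by a measure chosen at an initial stage.

\begin{lemma}\label{lem:guess}
Let $(Z_\beta)_{\beta<\kappa}$ be an increasing sequence of small subsets of $P$, with union $Z$. It is forced that for every $x\in j(Z)$ there are $\beta<\kappa$ and $m\in F(Z_\beta)$ such that $x$ is $m$-random over $V$.
\end{lemma}

\begin{proof}
Let $f\colon\kappa\to Z$, and let $E\subseteq\kappa$ have positive measure. It is enough to find a stronger condition that forces the conclusion for $[f]$.

Define a measure $m_0$ on $P$ by $m_0(B)=\nu(E\cap f^{-1}(B))/\nu(E)$. Then $Z$ is $m_0$-full. By Lemma~\ref{lem:fubini}(c), some $Z_\beta$ is not $m_0$-null. Lemma~\ref{lem:catch} gives $m\in F(Z_\beta)$ and a Borel set $H$ with $m_0(H)>0$, on which $m_0$ is absolutely continuous with respect to $m$.

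Put $E'=E\cap f^{-1}(H)$, a set of positive measure. If $B$ is an $m$-null Borel set, then $m_0(B\cap H)=0$, so $E'\cap f^{-1}(B)$ is $\nu$-null. Hence $E'$ forces that $[f]$ is $m$-random over $V$.
\end{proof}

\subsection{Covering by few Borel sets}

Let $A\subseteq P$, and let $\cS$ be a family of Borel subsets of $P$. We say that $\cS$ \textbf{catches the measures on $A$} if for every measure $m$ for which $A$ is full, there is an $S\in\cS$ with $m(S)>0$.

\begin{lemma}\label{lem:cover}
If $\cS$ catches the measures on $A$, then a small subfamily of $\cS$ covers $A$.
\end{lemma}

\begin{proof}
For each measure $m$ on $P$, let $S_m$ be a union of countably many members of $\cS$ with the largest possible $m$-measure. Then $m(S\setminus S_m)=0$ for all $S\in\cS$.

Suppose that no small subfamily covers $A$. We choose $x_\alpha\in A$ by recursion on $\alpha<\kappa$, writing $Z_\beta=\{x_\alpha:\alpha<\beta\}$, such that
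\begin{equation}\label{eq:avoid}
x_\alpha\notin S_m\quad\text{whenever }\beta\le\alpha\text{ and }m\in F(Z_\beta).
\end{equation}
This is possible, since each $F(Z_\beta)$ is small and $\kappa$ is regular. Let $f(\alpha)=x_\alpha$.

In $V[G]$, Lemma~\ref{lem:guess} gives $\beta<\kappa$ and $m\in F(Z_\beta)$ such that $[f]$ is $m$-random over $V$. By~\eqref{eq:avoid}, $f^{-1}(S_m)\subseteq\beta$, so $[f]\notin j(S_m)$. By randomness, $[f]\notin j(S\setminus S_m)$ for all $S\in\cS$. Thus $[f]\notin j(S)$ for all $S\in\cS$.

As this holds for every generic $G$, each set $f^{-1}(S)$ is $\nu$-null. So the law of $f$ is a measure for which $A$ is full and all members of $\cS$ are null, a contradiction.
\end{proof}

A second use of the ultrapower makes the bound uniform.

\begin{lemma}\label{lem:uniform}
There is a cardinal $\theta<\kappa$ such that for all $P$, $A$ and $\cS$: if $\cS$ catches the measures on $A$, then at most $\theta$ many members of $\cS$ cover $A$.
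\end{lemma}

\begin{proof}
Otherwise every cardinal below $\kappa$ has a counterexample. By elementarity, and as $\kappa<j(\kappa)$, there are $P$, $A$, $\cS$ in $M$ such that $M$ thinks: $\cS$ catches the measures on $A$, but no subfamily of size at most $\kappa$ covers $A$.

As $M$ and $V[G]$ have the same reals, $\cS$ also catches the measures on $A$ in $V[G]$. By Facts~\ref{facts:quoted}(d), $\kappa$ is atomlessly measurable in $V[G]$, so Lemma~\ref{lem:cover} holds there. Hence in $V[G]$ a sequence of fewer than $\kappa$ members of $\cS$ covers $A$. This sequence belongs to $M$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:theta}
Let $\theta<\kappa$ be as in Lemma~\ref{lem:uniform}.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $\mathfrak d\le\theta$.
\item If $m$ is a measure on $P$, then every set that is not $m$-null has a subset of size at most $\theta$ that is not $m$-null.
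\item Every universally measurable subset of $P$ is a union of at most $\theta$ Borel sets.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Every measure on $\omega^\omega$ gives positive measure to some compact set, and so to some set $\{x:(\forall n)\,x(n)\le y(n)\}$. Hence $\theta$ many sets of this form cover $\omega^\omega$.

(b) Suppose that $X\subseteq P$ is not $m$-null, and let $C,N$ be as in Lemma~\ref{lem:fubini}(a). Put $S_x=\{u\in C:x\notin N_u\}$. If $\rho$ is a measure on $C$, then by Fubini's theorem $\rho(S_x)=1$ for $m$-almost all $x$, and thus for some $x\in X$. So $\{S_x:x\in X\}$ catches the measures on $C$. Choose $X'\subseteq X$ of size at most $\theta$ with $C=\bigcup_{x\in X'}S_x$. Then no $N_u$ contains $X'$.

(c) If $A$ is universally measurable, then the Borel subsets of $A$ catch the measures on $A$.
\end{proof}

For random extensions, a statement like (c) was proved in~\cite{LNS}.

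\begin{remark}
In~\cite{KTT}, a dominating family survives the ultrapower because each mixture is bounded by a single old real. That property holds here too, but on its own it does not give $\mathfrak d<\kappa$. Indeed, take a measurable $\kappa$ and force $\kappa<\mathfrak b$ by a ccc forcing. Then $\kappa$ carries a $\kappa$-complete $\aleph_1$-saturated ideal, and every $\kappa$-sequence in $\omega^\omega$ is bounded. Our proof depends on Fubini's theorem, through Lemma~\ref{lem:few}.
\end{remark}

\subsection{The ultrapower of a matrix}

We now construct a $\kappa\times\omega_1$ matrix of bits in $V$, and show that the new part of its image is given by a random matrix in the sense of Section~\ref{sec:measure}.

The difficulty is that each stage of the construction can only take care of a small family of countable index sets, whereas a random matrix has to deal with all countable index sets from $V$. For $\alpha<\kappa^*$, we write $j(\cC)_\alpha$ for the $\alpha$-th term of $j((\cC_\beta)_{\beta<\kappa})$, and similarly $j(\cC^+)_\alpha$ and $j(\cC^*)_\alpha$.

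\begin{lemma}\label{lem:ground}
Let $\alpha<\kappa^*$, and let $a_0\subseteq\alpha$ be a countable set in $V$. Then there is in $V$ a countable set $a$ with $a_0\subseteq a\subseteq\alpha$ that is forced to belong to $j(\cC^*)_\alpha$.
\end{lemma}

\begin{proof}
By elementarity and Facts~\ref{facts:ultra}(c), $j(\cC)_\alpha$ is forced to be cofinal in the countable subsets of $\alpha$. Working in $V$ and using Facts~\ref{facts:ultra}(d), choose countable sets $a_\xi\subseteq\alpha$ and names $\dot c_\xi$ for $\xi<\omega_1$, starting with $a_0$ and taking unions at limits, such that it is forced that
\[
\dot c_\xi\in j(\cC)_\alpha\quad\text{and}\quad a_\xi\subseteq\dot c_\xi\subseteq a_{\xi+1}.
\]
The set $b=\bigcup_{\xi<\omega_1}a_\xi$ is in $V$, and has order type less than $\omega_2$. In $V[G]$, it is also the union of the weakly increasing sequence $(c_\xi)_{\xi<\omega_1}$, which belongs to $M$. So $b$ is forced to be in $j(\cC^+)_\alpha$.

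Choose $d\in\cD$ with $e_b^{-1}[a_0]\subseteq d$, and put $a=e_b[d\cap\otp(b)]$. Then $a\in V$ and $a_0\subseteq a$. As $\cD$ is a small family of countable subsets of $\omega_2$, we have $j(\cD)=\cD$. The enumeration $e_b$ is the same in $M$ and in $V$. So $a$ is forced to be in $j(\cC^*)_\alpha$, by Definition~\ref{def:star}.
\end{proof}

In the following, $\gamma$ ranges over $\omega_1$, and $\delta$ over $\omega_1\setminus\omega$. Put
\[
P_{\gamma,\delta}=\{0,1\}^{\gamma\times\delta}\times\{0,1\}^\delta ,
\]
where ``thin'' refers to the measure $\mu_\delta$ on the second factor. The thin sets are closed under countable unions. So for each measure $m$ on $P_{\gamma,\delta}$ we can fix a thin set $T_m$ such that $m(T\setminus T_m)=0$ for all thin $T$.

\begin{definition}\label{def:matrix}
We choose $x_\alpha\in\{0,1\}^{\omega_1}$ by recursion on $\alpha<\kappa$. For $a\subseteq\alpha$ of order type $\gamma$, write
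\[
y(a,\delta)=\bigl(x_{e_a(\iota)}(\xi)\bigr)_{\iota<\gamma,\,\xi<\delta}
\quad\text{and}\quad
z(\alpha,a,\delta)=\bigl(y(a,\delta),\,x_\alpha\res\delta\bigr)\in P_{\gamma,\delta}.
\]
Let
\[
Z^{\gamma,\delta}_\beta=\{z(\alpha,a,\delta):\alpha<\beta,\ a\in\cC^*_\alpha,\ \otp(a)=\gamma\}.
\]
At stage $\alpha$ we require, for all $\gamma$ and $\delta$, and all $a\in\cC_\alpha^*$ of order type $\gamma$:
\begin{equation}\label{eq:matrix}
z(\alpha,a,\delta)\notin T_m\quad\text{whenever }\beta\le\alpha\text{ and }m\in F(Z^{\gamma,\delta}_\beta).
\end{equation}
\end{definition}

At stage $\alpha$, the sets $y(a,\delta)$ and $Z_\beta^{\gamma,\delta}$ for $\beta\le\alpha$ are already determined, and the latter are small. So there are fewer than $\kappa$ requirements, and each excludes a $\mu_{\omega_1}$-null set of candidates for $x_\alpha$. By Facts~\ref{facts:quoted}(c), a suitable $x_\alpha$ exists.

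Let $(x'_\alpha)_{\alpha<\kappa^*}$ be the image of $(x_\alpha)_{\alpha<\kappa}$ under $j$. For $\alpha<\kappa^*$ and $\xi<\omega_1$, choose in $V$ a function $X_{\alpha,\xi}\colon\kappa\to\{0,1\}$ such that $x'_\alpha(\xi)=[X_{\alpha,\xi}]$ is forced. (Take the characteristic function of a set representing the truth value of $x'_\alpha(\xi)=1$.) Put $I=\kappa^*\setminus\kappa$.

\begin{lemma}\label{lem:israndom}
$(X_{\alpha,\xi})_{\alpha\in I,\,\xi<\omega_1}$ is a random matrix.
\end{lemma}

\begin{proof}
Fix $\alpha\in I$, a countable $a_0\subseteq I\cap\alpha$, and $\delta$. Let $a\supseteq a_0$ be given by Lemma~\ref{lem:ground}, and let $\gamma=\otp(a)$. Define $f\colon\kappa\to P_{\gamma,\delta}$ by
\[
f(i)=\Bigl(\bigl(X_{e_a(\iota),\xi}(i)\bigr)_{\iota<\gamma,\,\xi<\delta},\ \bigl(X_{\alpha,\xi}(i)\bigr)_{\xi<\delta}\Bigr).
\]
Then $[f]$ is the point $z(\alpha,a,\delta)$, computed in $M$ from the sequence $(x'_\beta)_{\beta<\kappa^*}$. As $a\in j(\cC^*)_\alpha$, this point belongs to $j(\bigcup_{\beta<\kappa}Z_\beta^{\gamma,\delta})$.

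By Lemma~\ref{lem:guess}, $[f]$ is $m$-random over $V$ for some $\beta<\kappa$ and $m\in F(Z^{\gamma,\delta}_\beta)$. With these parameters fixed, \eqref{eq:matrix} holds in $V$ at all stages from $\beta$ on. Since $\beta<\kappa\le\alpha$, elementarity gives $[f]\notin j(T_m)$. For each thin $T\in V$, the set $T\setminus T_m$ is $m$-null, so $[f]\notin j(T)$.

This is forced, so $f^{-1}(T)$ is $\nu$-null for every thin $T$. In other words, $(X_{\alpha,\xi})_{\xi<\delta}$ is $\mu_\delta$-random over $(X_{\eta,\xi})_{\eta\in a,\,\xi<\delta}$. It is then also $\mu_\delta$-random over the subfamily given by $a_0$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\kappa$ be atomlessly measurable. Then:
\begin{enumerate}
\item $\mathfrak d<\kappa$.
\item $\shr(\Null)<\kappa$.
\item There is a Sierpi\'nski set of size $\kappa$.
\item $\{0,1\}^\kappa$ has a non-null subset of size $\aleph_1$.
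\end{enumerate}
\end{theorem}

\begin{proof}
(1) and (2) follow from Corollary~\ref{cor:theta}(a) and~(b). By elementarity, it is enough to prove (3) and (4) in $M$ for $j(\kappa)$. Note that $I$ has size $j(\kappa)$ in $M$.

(3): We use the columns of the matrix. Let
\[
S=\{x'_\alpha\res\omega:\alpha\in I\}\in M .
\]
Let $C,N$ be as in Lemma~\ref{lem:fubini}(a) for $\mu_\omega$. By elementarity, each null subset of $\{0,1\}^\omega$ in $M$ is contained in a section $j(N)_{[g]}$, for some $g\colon\kappa\to C$ in $V$. By Lemma~\ref{lem:israndom}, the functions $(X_{\alpha,\xi})_{\xi<\omega}$, for $\alpha\in I$, satisfy the hypothesis of Lemma~\ref{lem:sierp}. So for all but countably many $\alpha\in I$ it is forced that $x'_\alpha\res\omega\notin j(N)_{[g]}$.

Thus in $M$ every null set contains $x'_\alpha\res\omega$ for only countably many $\alpha\in I$. Applied to singletons, this shows that $S$ has size $j(\kappa)$ in $M$. So $S$ is as required.

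(4): We use the rows. For $\xi<\omega_1$ let $r_\xi=(x'_\alpha(\xi))_{\alpha\in I}$, so that
\[
R=\{r_\xi:\xi<\omega_1\}
\]
is a subset of $\{0,1\}^I$ in $M$. Suppose that $R$ is $\mu_I$-null in $M$. Then its projection to some countable set of coordinates is null. By Facts~\ref{facts:ultra}(d) we can enlarge this set to a countably infinite $a\subseteq I$ from $V$. Let $C,N$ be as in Lemma~\ref{lem:fubini}(a) for $\mu_a$. (We identify $\{0,1\}^a$ with $\{0,1\}^\omega$ by a bijection from $V$.) Then there is a $g\colon\kappa\to C$ in $V$ such that $r_\xi\res a\in j(N)_{[g]}$ for all $\xi<\omega_1$.

By Lemmas~\ref{lem:israndom} and~\ref{lem:indep}, there is a $\delta<\omega_1$ such that the functions $(X_{\alpha,\xi})_{\alpha\in a}$, for $\delta\le\xi<\omega_1$, are independent with law $\mu_a$. In particular, each is $\mu_a$-random over any countably many earlier ones. By Lemma~\ref{lem:sierp}, there is a $\xi$ such that $r_\xi\res a\notin j(N)_{[g]}$ is forced, a contradiction.

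So $R$ is not null in $M$. As countable sets are null, it has size $\aleph_1$.
\end{proof}

\subsection{The top row of the diagram}

The same tools show that $\cov(\Null)$ has to grow with the continuum.

\begin{lemma}\label{lem:local}
Let $\cB$ be a small family of Borel subsets of $\{0,1\}^\omega$. There is a small set $K$ of measures such that every real avoids all $m$-null members of $\cB$, for some $m\in K$.
\end{lemma}

\begin{proof}
Let $B_m$ be the union of the $m$-null members of $\cB$. If the lemma fails, we can choose reals $f(\alpha)$ for $\alpha<\kappa$, writing $Z_\beta=f''\beta$, such that $f(\alpha)\in B_m$ whenever $\beta\le\alpha$ and $m\in F(Z_\beta)$.

By Lemma~\ref{lem:guess}, $[f]$ is $m$-random over $V$ for some $\beta<\kappa$ and $m\in F(Z_\beta)$. By construction $[f]\in j(B_m)$. But $\cB$ is small, so $j(B_m)$ is the union of the sets $j(B)$ for the $m$-null $B\in\cB$. This contradicts randomness.
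\end{proof}

Let $Q$ be the Polish space of measures on $\{0,1\}^\omega$, and let $\chi$ be a large regular cardinal. We call $W\prec H(\chi)$ \textbf{closed} if $\kappa+1\subseteq W$, the function $F$ for the space $Q$ belongs to $W$, and every small subset of $W$ is contained in a small element of $W$. Note that small elements of such a $W$ are subsets of $W$.

\begin{lemma}\label{lem:overW}
If $W$ is closed, then for every real $x$ there is a measure $m\in W$ such that $x$ avoids all $m$-null Borel sets in $W$.
\end{lemma}

\begin{proof}
Put $A=Q\cap W$. Suppose that for each $m\in A$ there is an $m$-null Borel set $H_m\in W$ with $x\in H_m$. Let
\[
S_m=\{m'\in Q:m'(H_m)=0\},
\]
a Borel subset of $Q$.

We claim that $\{S_m:m\in A\}$ catches the measures on $A$. Let $\rho$ be a measure on $Q$ for which $A$ is full. By Corollary~\ref{cor:theta}(b), $A$ has a small subset that is not $\rho$-null. This subset is contained in a small $Z\subseteq Q$ with $Z\in W$. Then $F(Z)\subseteq W$. By Lemma~\ref{lem:catch}, some $\rho'\in F(Z)$ is not singular to $\rho$. The barycentre $m=\int m'\,d\rho'(m')$ belongs to $A$. From $m(H_m)=0$ we get $\rho'(S_m)=1$, and so $\rho(S_m)>0$. This proves the claim.

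By Lemma~\ref{lem:cover}, there is a small $A_0\subseteq A$ with $A\subseteq\bigcup_{m\in A_0}S_m$. Choose a small family $\cB\in W$ of Borel sets that contains $H_m$ for all $m\in A_0$. By elementarity, the set $K$ of Lemma~\ref{lem:local} can be found in $W$, and then $K\subseteq A$. So for some $m'\in A$, the real $x$ avoids all $m'$-null members of $\cB$. But $m'\in S_m$ for some $m\in A_0$, and then $H_m$ is an $m'$-null member of $\cB$ that contains $x$.
\end{proof}

\begin{theorem}\label{thm:cov}
Let $\kappa$ be atomlessly measurable. If $\kappa\le\lambda<\cont$ and $\cf([\lambda]^{<\kappa},\subseteq)=\lambda$, then $\cov(\Null)>\lambda$. In particular,
\[
\cov(\Null)\ge\min(\cont,\kappa^{+\omega}).
\]
\end{theorem}

\begin{proof}
Let $\lambda$ many null Borel sets be given. There is a closed $W$ of size $\lambda$ that has all of them as elements: take the union of an elementary chain $(W_i)_{i<\kappa}$ of models of size $\lambda$, where $W_0$ contains the required objects and $W_{i+1}$ includes a cofinal subset of $[W_i]^{<\kappa}$.

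Choose a real $x\notin W$, and let $m\in W$ be given by Lemma~\ref{lem:overW}. The set $D$ of atoms of $m$ is a countable element of $W$, so $x\notin D$. Hence the complement of $D$ is not $m$-null. Let $m_0\in W$ be the normalized restriction of $m$ to this complement. Then $m_0$ vanishes on points, and $x$ avoids all $m_0$-null Borel sets in $W$. By the isomorphism theorem for measures~\cite[17.41]{Kec} and elementarity, there is a Borel bijection $\phi\in W$ of $\{0,1\}^\omega$ that carries $m_0$ to $\mu_\omega$. The real $\phi(x)$ avoids all the given null sets.

The last statement follows from $\cov(\Null)\ge\kappa$, since $\cf([\kappa^{+n}]^{<\kappa},\subseteq)=\kappa^{+n}$ for all $n\in\omega$.
\end{proof}

If $\cont<\kappa^{+\omega}$, then Theorems~\ref{thm:main} and~\ref{thm:cov} give the values announced in the introduction:
\begin{multline*}
\aleph_1=\add(\Null)=\add(\Meag)=\cov(\Meag)=\non(\Null)\le\mathfrak b\le\mathfrak d<\kappa\le{}\\
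\le\cov(\Null)=\non(\Meag)=\cof(\Meag)=\cof(\Null)=\cont .
\end{multline*}

For regular values there are no further restrictions, by the following standard construction. Assume GCH, let $\kappa$ be measurable, and let $\aleph_1\le\lambda_1\le\lambda_2<\kappa\le\lambda_3$ be regular. By~\cite{Hec}, a ccc forcing of size less than $\kappa$ forces $\mathfrak b=\lambda_1$ and $\mathfrak d=\lambda_2$; it keeps $\kappa$ measurable. Then add $\lambda_3$ random reals. This does not change $\mathfrak b$ or $\mathfrak d$, makes $\cont=\lambda_3$, and by~\cite{Sol} makes $\kappa$ atomlessly measurable.

\end{document}
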